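\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{cor}[thm]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{Def}{\bf Definition}[section]
\numberwithin{equation}{section}

\newcommand{\re}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\lambda}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The asymptotic geometry of the middle ends of properly embedded minimal surfaces}
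\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns the class $\M$ of connected minimal surfaces that are properly embedded in $\re^3$ and have more than one end. Collin \cite{col} proved that every annular end of a surface in $\M$ approaches a plane or a half-catenoid. We ask whether the same is true of ends of infinite genus.

Some terminology is needed. A \emph{representative} of an end is a proper subdomain with compact boundary that contains the end. Each $M\in\M$ has a limit tangent plane at infinity \cite{chm}, which we take to be horizontal. Frohman and Meeks \cite{fm} ordered the ends of $M$ by height, and an end other than the highest and the lowest is called a \emph{middle end}. Put $r=\sqrt{x_1^2+x_2^2}$. Collin, Kusner, Meeks and Rosenberg \cite[Theorem 1.2 and Section 2]{ckmr} showed that a middle end has a one-ended representative which lies in a region $|x_3|\le c\ln r$, and whose area in the ball of radius $R$ is $(n+o(1))\pi R^2$. The positive integer $n$ is the \emph{multiplicity} of the end.

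That theorem verifies one consequence of a conjecture recorded in the introduction of \cite{ckmr}: \emph{every middle end is $C^0$-asymptotic to a plane or to an end of a catenoid, with a finite multiplicity which exceeds one if the genus is infinite.} The case of finite genus is known \cite{hm,col}. We prove the conjecture in general, together with a rate of convergence.

\begin{thm}\label{main}
Let $e$ be a middle end of $M\in\M$, of multiplicity $n$ and of any genus. Then there are $a,b\in\re$ and a representative of $e$ on which
$$x_3=a\ln r+b+O(r^{-1/n}).$$
Thus $e$ is asymptotic to a horizontal plane if $a=0$, and to an end of a vertical catenoid otherwise. If $n=1$, then $e$ is annular.
\end{thm}

Embeddedness serves only to place the end between two catenoids. By \cite[Section 2]{ckmr}, an immersed end in this position also has an integer multiplicity, and Theorem \ref{main} is a special case of the next result.

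\begin{thm}\label{imm}
Let $E$ be a connected, properly immersed minimal surface with compact boundary and one end, contained in $\{|x_3|\le c\ln r,\ r\ge2\}$. Let $n$ be its multiplicity. There are constants $a,b,A_0$ with the following properties.
\begin{enumerate}
\item[(i)] $x_3=a\ln r+b+O(r^{-1/n})$ on $E$. If $n=1$, the end is annular.
\item[(ii)] The points of $\{r>R\}\subset\re^2$ that do not have exactly $n$ preimages under the vertical projection of $E$ form a set of area $O(R^{-2/n})$.
\item[(iii)] The flux vector of the end is $(0,0,2\pi na)$.
\item[(iv)] $\Area(E\cap\{r\le R\})=n\pi R^2+n\pi a^2\ln R+A_0+O(R^{-1/n})$.
\end{enumerate}
For every $n$ there is such an $E$ for which the error term in (i) is not $o(r^{-1/n})$.
\end{thm}

Parts (i) and (ii) together say that $E$ and its model end are each within distance $O(r^{-1/n})$ of the other. Part (iii) replaces the flux inequalities of \cite[Section 3]{ckmr} by an equality. Top and bottom ends behave in the same way unless their area grows too fast.

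\begin{cor}\label{top}
If an end of $M\in\M$ has a representative with quadratic area growth, then it has a representative satisfying (i)--(iv).
\end{cor}

Our examples for $n\ge2$ are not embedded, and we do not decide whether embedded middle ends of infinite genus exist.

Two recent papers are close to this one. Colding and Minicozzi \cite{cm} obtain Euclidean volume growth from sublinear height in all dimensions, and show that in a slab the area ratios converge at the rate $R^{-2}$. Those conclusions concern area rather than height. Bi \cite{bi} classifies the properly embedded minimal surfaces without boundary that have density two at infinity. Near a double plane, that proof uses subharmonic limits of the two sheets, horizontal variations and logarithmic convexity. All three reappear below. Here the number of sheets is arbitrary, and the boundary prevents the use of reflection, so we need estimates whose errors can be summed over all scales. For recent work on the local theory of stationary varifolds at higher multiplicity, which we do not use, see \cite{kmw,oai}.

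The underlying mechanism is the balancing of horizontal forces on small necks, which Traizet \cite{tr} established for limits of surfaces of finite total curvature. Section 4 is a version of Almgren's frequency argument \cite{alm}. Other borrowed ideas are noted where they occur.

The plan is as follows. In Section 2 we show that $x_3-a\ln r$ has a limit. In Section 3 we approximate $E$ by $n$ ordered functions whose partial sums are subharmonic, and prove a balancing inequality for them. In Section 4 we deduce the rate of decay, finish the proofs, and give the examples.

\section{Convergence of middle ends}

From now on $E$ is as in Theorem \ref{imm}, and we work outside a large compact set. The letters $C,c$ denote positive constants that may depend on $E$. Standard facts about monotonicity and varifolds are taken from \cite{si}.

Let $t=\ln r$, let $\theta$ be the polar angle, and let $\zeta=(\zeta_1,\zeta_2)=(t,\theta)$ be the resulting map from $E$ to the flat cylinder $Z=\mathbb C/2\pi i\mathbb Z$. The operators $\nabla,\Delta_E$ act on $E$, and $D,\Delta$ act on $Z$. Balls in $\re^3$ are written $B(p,\rho)$, and disks in $Z$ or $\re^2$ are written $\dd(y,\rho)$. Put $d\mu=r^{-2}dA$.

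Let $(N_1,N_2,N_3)$ be a unit normal in the frame $(e_r,e_\theta,e_3)$; its sign will never matter. Set $N=(N_1,N_2)$ and $g=|N|=|\nabla x_3|$. Since $t$ and $\theta$ are harmonic in $\re^3$ and $E$ is minimal,
\begin{equation}\label{basic}
r^2\,\nabla\zeta_i\cdot\nabla\zeta_j=\delta_{ij}-N_iN_j,\qquad
\Delta_Et=\frac{N_1^2-N_2^2}{r^2},\qquad |\Delta_E\zeta_i|\le \frac{g^2}{r^2}.
\end{equation}
Let $E_s=E\cap\{|t-s|\le2\}$. Quadratic area growth, the Caccioppoli inequality for $x_3$, and monotonicity give, for $p\in E$ and $\rho\le r(p)/2$,
\begin{equation}\label{area}
\mu(E_s)\le C,\qquad \int_{E_s}g^2\,dA\le Cs^2,\qquad
\pi\rho^2\le\Area(E\cap B(p,\rho))\le C\rho^2 .
\end{equation}
Fix a smooth $\chi\colon\re\to[0,1]$, supported in $(-2,2)$ and equal to $1$ on $[-1,1]$. We write
$$\chi_s=\chi(t-s),\qquad I_\phi(s)=\int_E\chi_s\,\phi\,|\nabla t|^2\,dA .$$

\begin{lem}\label{limit}
There are $a,b\in\re$ such that $x_3-at\to b$ at the end of $E$.
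\end{lem}

We need three preliminary lemmas. The first, in the spirit of \cite{bg}, says that a function of small energy which takes some value must stay near that value on a set of definite area.

\begin{lem}\label{point}
There is $c_0>0$ with the following property. Let $p\in E$ and $\rho\le r(p)/2$, let $f$ be smooth and $\Lambda$-Lipschitz on $B=B(p,\rho)$, and let $0<\eta\le\Lambda\rho$. If
$$\bigl(1+\ln(\Lambda\rho/\eta)\bigr)\int_{E\cap B}|\nabla f|^2\,dA\le c_0\eta^2,$$
then $E\cap B\cap\{|f-f(p)|\le2\eta\}$ has area at least $\rho^2$.
\end{lem}

\begin{proof}
The function $\psi=\min\{1,(2-|f-f(p)|/\eta)_+\}$ equals $1$ on $B(p,\rho_0)$, where $\rho_0=\eta/\Lambda$. The monotonicity formula with weight $\psi$ gives
$$\frac{d}{d\tau}\Bigl(\tau^{-2}\int_{E\cap B(p,\tau)}\psi\Bigr)\ge-\tau^{-2}\int_{E\cap B(p,\tau)}|\nabla\psi| .$$
Integrating from $\rho_0$ to $\rho$, we obtain
$$\pi\le\rho^{-2}\int_{E\cap B}\psi+\int_{E\cap B}\frac{|\nabla\psi|}{\max\{\rho_0,|x-p|\}} .$$
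By \eqref{area}, $\int_{E\cap B}\max\{\rho_0,|x-p|\}^{-2}\le C(1+\ln(\rho/\rho_0))$. So the last term is at most $C\sqrt{c_0}$ by Cauchy--Schwarz.
\end{proof}

\begin{lem}\label{cluster}
Let $f$ be smooth and uniformly Lipschitz on the balls $B(p,r(p)/2)$, $p\in E$, and bounded on $E$. Suppose that $\int_Et|\nabla f|^2dA<\infty$, and that $I_{\Psi(f)}(s)$ converges as $s\to\infty$ for every smooth convex $\Psi\ge0$. Then $f$ has a limit at the end of $E$.
\end{lem}

\begin{proof}
On a compact interval every smooth function is a difference of two such $\Psi$. Hence the measures $f_\#(\chi_s|\nabla t|^2dA)$ converge weakly to a finite measure $m$. By \eqref{basic} and \eqref{area}, so do the measures $f_\#(\chi_s\,d\mu)$.

Suppose that $p_k$ diverges and $f(p_k)\to z$. For fixed $\eta>0$ and large $k$, Lemma \ref{point} applies with $\rho=r(p_k)/2$. It gives $m([z-3\eta,z+3\eta])\ge1/9$. Thus $m(\{z\})\ge1/9$, and $f$ has only finitely many cluster values at infinity. Because $E$ has one end, the set of cluster values is connected.
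\end{proof}

\begin{lem}\label{convex}
Suppose that $0\le\phi\le Ct$ and $\Delta_E\phi\ge k-C|\Delta_Et|$, where $k\ge0$. Then $I_\phi(s)/s$ converges and $\int_Ek\,dA<\infty$. If the limit is zero, then $I_\phi(s)$ converges and $\int_Etk\,dA<\infty$.
\end{lem}

\begin{proof}
Integration by parts gives
$$I_\phi''(s)=\int_E\chi_s\,\Delta_E\phi\,dA-\int_E\chi'(t-s)\,\phi\,\Delta_Et\,dA .$$
Since $\int_{E_s}|\Delta_Et|\,dA\le Cs^2e^{-2s}$, the function $J=I_\phi+e^{-s}$ satisfies $J''\ge\int_E\chi_sk\,dA$ on some half-line $[s_0,\infty)$. It is convex and $0\le J\le Cs$, so $J'$ has a finite limit and $J''$ is integrable. If that limit is zero, then $J$ decreases and $\int_{s_0}^\infty(s-s_0)J''\,ds\le J(s_0)$.
\end{proof}

\noindent{\bf Proof of Lemma \ref{limit}:}
Let $\Psi\ge0$ be smooth and convex, and put $f=x_3/t$. Then
$$\Delta_E\bigl(t\Psi(f)\bigr)=t\Psi''(f)|\nabla f|^2+\bigl(\Psi(f)-f\Psi'(f)\bigr)\Delta_Et ,$$
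and $I_{t\Psi(f)}(s)/s-I_{\Psi(f)}(s)\to0$. Lemma \ref{convex} therefore supplies the hypotheses of Lemma \ref{cluster}, the energy bound coming from $\Psi(z)=z^2$. So $f$ has a limit $a$.

Now let $f_1=x_3-at$, which is $o(t)$. Lemma \ref{convex} applied to $\sqrt{1+f_1^2}$ shows that $\int\chi_s|f_1|\,d\mu$ is bounded. On $E\cap B(p,r(p)/2)$ the subharmonic function $|x_3-at(p)|$ differs from $|f_1|$ by at most $|a|$. The mean value inequality then shows that $f_1$ is bounded. Finally,
$$\Delta_E\Psi(f_1)\ge\Psi''(f_1)|\nabla f_1|^2-C|\Delta_Et| ,$$
so the second part of Lemma \ref{convex} and Lemma \ref{cluster} show that $f_1$ has a limit.\qed

\medskip
We record some consequences for later use. Put
$$v=x_3-at-b,\qquad h(T)=e^{-T/2}+\sup_{t\ge T}|v|,\qquad H(s)=\int_E\chi_sv^2\,d\mu .$$
By \eqref{basic} and Lemma \ref{limit}, $\Delta_E(v^2+r^{-2})\ge2|\nabla v|^2+4r^{-4}-o(1)r^{-2}g^2$. Since $g^2\le2|\nabla v|^2+2a^2r^{-2}$, it follows that, far out,
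\begin{equation}\label{sub}
\Delta_E(v^2+r^{-2})\ge|\nabla v|^2 .
\end{equation}
For large $T$ this implies
\begin{equation}\label{hH}
\begin{gathered}
h(T)^2\le C\bigl(H(T)+e^{-T}\bigr),\qquad H(T+2)\le Ch(T)^2,\\
\int_{\{t\ge T+3\}}(t-T-2)|\nabla v|^2\,dA\le Ch(T)^2 .
\end{gathered}
\end{equation}
The first inequality follows from the maximum principle and the mean value inequality, and the second from \eqref{area}. For the third, repeat the proof of Lemma \ref{convex} with $\phi=(v^2+r^{-2})/h(T)^2\le2$ and $s_0=T+2$.

Let $(\Xi,\Xi_3)\in\re^2\times\re$ be the components of $r\nabla v$ in the frame $(e_r,e_\theta,e_3)$, and let $\ba=(a,0)$. Projecting $re_3-ae_r$ to the tangent plane gives
$$\ba+\Xi=-(rN_3-aN_1)N,\qquad \Xi_3=rg^2+aN_1N_3 .$$
Consequently
\begin{equation}\label{normal}
r^2g^4\le C(\Xi_3^2+r^{-2}),\qquad
r^2N\otimes N=(\ba+\Xi)\otimes(\ba+\Xi)+O(r^2g^4+r^{-2}).
\end{equation}

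\section{Balancing}

For a function on $Z$, the symbol $\|\cdot\|$ denotes the $L^2(d\theta)$ norm on the circle with a given value of $t$. Subscripts $t,\theta$ denote derivatives.

\begin{Def}
A map $u=(u_1,\dots,u_n)$ on a half-cylinder $\{t>t_0\}$ is \emph{admissible} if $2\ge u_1\ge\dots\ge u_n\ge-2$, each sum $U_j=u_1+\dots+u_j$ is subharmonic, and $U_n$ is harmonic. It is \emph{$\ve$-balanced} if
$$\|u_t\|^2\le\|u_\theta\|^2+\ve$$
for all $t>t_0$ outside a set of measure at most $\ve$.
\end{Def}

\begin{thm}\label{model}
There is $\gamma=\gamma(n)>0$ with the following property. For all large $T$ and $\ve=e^{-\gamma T}$, there is a smooth, admissible, $\ve$-balanced map $u$ on $\{t>0\}$ such that
$$\Bigl|\int_Z\chi_s|u|^2-\frac{H(T+8+s)}{h(T)^2}\Bigr|\le\ve\qquad\text{for all }s\ge2 .$$
\end{thm}

We begin with two facts about a smooth admissible map on $\{t>0\}$. Summation by parts gives $u\cdot\Delta u=\sum_{j<n}(u_j-u_{j+1})\Delta U_j\ge0$, so
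\begin{equation}\label{usq}
\Delta|u|^2\ge2|Du|^2 .
\end{equation}
Next, in the coordinate $e^{-y}$, $y\in Z$, a bounded subharmonic function on $\{t>0\}$ extends to the unit disk. Its Laplacian therefore has bounded mass on $\{t>1\}$. Let $\la_j$ be the measure $\Delta U_j$ restricted to $\{t>1\}$, with $\la_0=\la_n=0$, and let $\la=\sum\la_j$. Then $\la(Z)\le C$, and the Riesz decomposition gives, for $t\ge2$,
\begin{equation}\label{riesz}
Du_j(y)=\int\Kc(y-y')\,d(\la_j-\la_{j-1})(y')+O(e^{-t}),\qquad
\overline{\Kc(y)}=\frac1{2\pi(e^y-1)} .
\end{equation}
Here vectors are written as complex numbers, and the constants depend only on $n$.

The next lemma counts sheets. It uses the stopping time argument of Almgren's Lipschitz approximation \cite{alm}. Let $\Pi$ denote vertical projection.

\begin{lem}\label{count}
For each $\Lambda$ there are $\ve_0,C>0$ with the following property. Let $\Sigma$ be a minimal surface without boundary, properly immersed in $\dd(x_0,2\rho)\times\re$, with $\Area\Sigma\le\Lambda\rho^2$ and $\int_\Sigma g^4\le\ve_0\rho^2$. Let $\mathbf n(x)$ be the number of points of $\Sigma$ over $x$. Then, for some integer $m\ge0$, each of the measures
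$$(\mathbf n-m)\,dx\qquad\text{and}\qquad\Pi_\#\bigl((1-\tfrac12g^2)\,dA\bigr)-m\,dx$$
has total variation at most $C\int_\Sigma g^4$ on $\dd(x_0,\rho)$.
\end{lem}

\begin{proof}
We have $1-\frac12g^2=|N_3|+\frac12(1-|N_3|)^2$ and $(1-|N_3|)^2\le g^4$, so it suffices to treat the first measure. Normalize $x_0=0$ and $\rho=1$. Let $\Sigma(x,s)$ be the part of $\Sigma$ over $\dd(x,s)$, and put $\Theta(x,s)=\Area\Sigma(x,s)/\pi s^2$.

We claim that there is a small $\ve_1>0$ such that, if $\Theta(x,s)\le2\Lambda+2$ and $\int_{\Sigma(x,s)}g^4\le\ve_1s^2$, then a single integer is within $1/4$ of $\Theta(x',s')$ for all $\dd(x',s')\subset\dd(x,3s/4)$ with $s'\ge s/8$. Indeed, take $s=1$ and a sequence of such surfaces with $\int g^4\to0$. By monotonicity, $\Sigma(x,9/10)$ is covered by boundedly many unit balls. We may therefore translate its components vertically into a fixed slab. By Allard's compactness theorem, a subsequence converges to a stationary integral varifold with horizontal tangent planes. Its projection is stationary and integral, so it has constant integer multiplicity by the constancy theorem. This proves the claim.

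Applied to $\dd(0,2)$, the claim gives an integer $m$ with $|\Theta(x,s)-m|\le1/4$ for $|x|\le1$ and $1/4\le s\le1/2$. Let $s(x)$ be the supremum of those $s\le1/2$ for which $\int_{\Sigma(x,s)}g^4>\ve_1s^2$, or $0$ if there are none. With $\ve_0=\ve_1/100$ we have $s(x)\le1/10$. Applying the claim at successive dyadic scales shows that $|\Theta(x,s)-m|\le1/4$ whenever $s(x)<s\le1/2$.

Suppose that $x$ is a regular value of $\Pi$ with $s(x)=0$. Letting $s\to0$ and summing over the fiber, we find that $\sum|N_3|^{-1}$ is within $1/4$ of $m$ and that $\sum g^4\le\ve_1$. As $\ve_1$ is small, $\mathbf n(x)=m$. By Vitali's lemma, the set $\{s(x)>0\}$ is covered by disks $\dd(x_i,5s(x_i))$ with the $\dd(x_i,s(x_i))$ disjoint. Hence
$$\int_{\dd(0,1)}|\mathbf n-m|\,dx\le C\sum s(x_i)^2\le C\ve_1^{-1}\int_\Sigma g^4 .\qedhere$$
\end{proof}

Apply the lemma to $E$ over the disks $\dd(x,|x|/2)$, using \eqref{area}. The resulting integer is locally constant in $x$, and equals $n$ by the area growth. Thus
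\begin{equation}\label{tv}
\zeta_\#\mu-n\,dy\ \text{ has total variation at most }Cs^2e^{-2s}\text{ on }\{|t-s|\le2\}.
\end{equation}

We now construct $u$. Let $\vt\in(0,1/2)$ be a constant, to be chosen later in terms of $n$ alone. For large $T$ put
$$h=h(T),\qquad\sigma=e^{-T/100},\qquad\eta=\sigma^{\vt/100}.$$
All constants below are independent of $T$. The trace-free part of a $2\times2$ matrix $A$ is written $A^\circ$.

\begin{lem}\label{approx}
On $\{t>T+4\}\subset Z$ there are a smooth admissible map $u$, a smooth symmetric matrix field $S$ with
\begin{equation}\label{divS}
\dv S=(\tr S,0),
\end{equation}
and points $p_1,\dots,p_K$ with $K\le\eta^{-4}$, such that the following holds. If
$$Q=\Bigl(\sum_jDu_j\otimes Du_j\Bigr)^\circ,\qquad\Lc=\{t>T+6\}\setminus\bigcup_i\dd(p_i,40\sigma),$$
then
$$\int_\Lc|S+Q|\le C\eta^{1/2},\qquad\Bigl|\int_Z\chi_s|u|^2-\frac{H(s)}{h^2}\Bigr|\le C\eta\quad(s\ge T+8).$$
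\end{lem}

\begin{proof}
\emph{Step 1: averages.} Put $w=v/h$ and $(\xi,\xi_3)=(\Xi,\Xi_3)/h$. On $E\cap\{t\ge T+3\}$ we have $|w|\le1$ and, by \eqref{hH},
\begin{equation}\label{energy}
\int|\nabla w|^2dA=\int(|\xi|^2+\xi_3^2)\,d\mu\le C,\qquad\int t|\nabla w|^2dA\le CT .
\end{equation}
Let $\omega$ be a standard mollifier on $Z$, supported in $\dd(0,\sigma)$, with $\omega\ge c\sigma^{-2}$ on $\dd(0,\sigma/2)$. For $y=(t,\theta)$ with $t>T+4$, define
$$d\mu_y=\omega(y-\zeta)\,d\mu,\qquad\av F(y)=\int_EF\,d\mu_y,\qquad\delta=\delta(y)=e^{-t}.$$
By \eqref{tv} and \eqref{energy}, $\av1=n+O(\sigma^{-2}t^2e^{-2t})$ and $\av{|\xi|^2}\le C\sigma^{-2}$. In particular $|\av1-n|\le\delta$.

For smooth $G$, with norms taken on $[-1,1]$, we have
\begin{align}
D\av{G(w)}&=\av{G'(w)\xi}+O(\delta\|G\|_{C^0}),\label{first}\\
\Delta\av{G(w)}&=\av{G''(w)(|\xi|^2+\xi_3^2)}+O(\delta\|G\|_{C^1}).\label{second}
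\end{align}
To prove \eqref{first}, integrate the divergence of $G(w)\omega(y-\zeta)\nabla\zeta_i$ over $E$. The error is exactly
$$\int_EG(w)\Bigl(\sum_j(\partial_j\omega)N_iN_j+\omega\,r^2\Delta_E\zeta_i\Bigr)d\mu .$$
By \eqref{basic} and \eqref{area}, it and its first derivatives in $y$ are $O(\sigma^{-4}t^2e^{-2t}\|G\|_{C^0})$. Integrating the divergence of $G'(w)\omega(y-\zeta)\nabla w$ gives
$$\dv\av{G'(w)\xi}=\av{G''(w)(|\xi|^2+\xi_3^2)}+O(\sigma^{-2}h^{-1}t^2e^{-2t}\|G'\|_{C^0}).$$
Since $h^{-1}\le e^{T/2}$, both formulas follow.

\smallskip
\emph{Step 2: the sheets.} The sum of the $j$ largest of $n$ numbers $w_i$ equals $\min_z\{jz+\sum_i(w_i-z)_+\}$. We imitate this formula; the computation is modeled on Kiselman's minimum principle \cite{ki}. Choose a smooth convex $G$ with $G(z)=z_+$ for $|z|\ge\eta/4$, and set
$$W(y,z)=\av{G(w-z)}+\delta z^2,\qquad\widetilde U_j(y)=\min_z\{jz+W(y,z)\}\quad(0\le j\le n).$$
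We have $W_{zz}>0$, and $j+W_z$ is negative at $z=-2$ and positive at $z=2$. So the minimum is attained at a unique $z_j(y)\in(-2,2)$, which is smooth in $y$ and decreasing in $j$. It satisfies $\av{G'(w-z_j)}=j+O(\delta)$. With $q=Dz_j$, formulas \eqref{first} and \eqref{second} give
\begin{align*}
\Delta\widetilde U_j&=\Delta_yW+2q\cdot D_yW_z+|q|^2W_{zz}\\
&\ge\av{G''(w-z_j)|\xi-q|^2}+2\delta|q|^2-C\delta(1+|q|)\ \ge\ -C\delta .
\end{align*}
As a minimum of affine functions of $j$, $\widetilde U_j$ is concave in $j$. Using $G(z)\ge z_+$ and testing with $z=\pm2$, we also find $\widetilde U_0=O(\delta)$ and $\widetilde U_n=\av w+O(\delta)$.

By \eqref{second}, $\Delta\av w=O(\delta)$. Let $\varphi$ be the potential of $\Delta\av w$ on $\{t>T+4\}$ for the kernel $\frac1{2\pi}\ln|1-e^{y'-y}|$. Then $\Delta\varphi=\Delta\av w$ and $|\varphi|+|D\varphi|\le Cte^{-t}$. Define
$$U_0=0,\qquad U_j=\widetilde U_j+j(n-j)e^{-t/2}\quad(0<j<n),\qquad U_n=\av w-\varphi,$$
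and $u_j=U_j-U_{j-1}$. For large $T$ the $U_j$ are subharmonic and concave in $j$, and $U_n$ is harmonic.

Put $\Gamma_0=0$, $\Gamma_n=1$, and $\Gamma_j=G'(w-z_j(y))$ for $0<j<n$. The functions $\psi_j=\Gamma_j-\Gamma_{j-1}$ are nonnegative and sum to $1$. Since $G(z)=zG'(z)+O(\eta)$ and $D\widetilde U_j=D_yW(y,z_j)$, we obtain
\begin{equation}\label{sheets}
\begin{gathered}
\av{\psi_j}=1+O(\delta),\qquad u_j=\av{\psi_jw}+O(\eta),\\
Du_j=\av{\psi_j\xi}+O(e^{-t/2}),\qquad DU_n=\av\xi+O(te^{-t}).
\end{gathered}
\end{equation}
In particular $|u_j|\le2$, so $u$ is admissible.

\smallskip
\emph{Step 3: clusters.} Consider the points $y$ with $t>T+6$ for which the integral of $t|\nabla w|^2dA$ over $\zeta^{-1}\dd(y,20\sigma)$ exceeds $\eta^3$. Let $\{p_i\}$ be a maximal $40\sigma$-separated set of such points. By \eqref{energy}, $K\le CT\eta^{-3}\le\eta^{-4}$.

Let $E'$ be the union of the sets $\zeta^{-1}\dd(y,10\sigma)$, $y\in\Lc$. For $p\in E'$, apply Lemma \ref{point} to $w$ with $\Lambda=2/h$ and $\rho=\sigma r(p)/10$. The logarithm is at most $Ct(p)$ and the energy is at most $2\eta^3/t(p)$, so the hypothesis holds. Hence
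\begin{equation}\label{mass}
\mu\{p'\in E:\ |\zeta(p')-\zeta(p)|<\sigma/4,\ |w(p')-w(p)|\le2\eta\}\ge c\sigma^2 .
\end{equation}

Fix $y\in\Lc$. By \eqref{tv}, $\mu(\zeta^{-1}\dd(y,11\sigma))\le C\sigma^2$. Together with \eqref{mass}, this bounds the size of any $5\eta$-separated set of values of $w$ on $\zeta^{-1}\dd(y,10\sigma)$. Cut the set of values at its gaps longer than $2\eta$. This divides $\zeta^{-1}\dd(y,10\sigma)$ into boundedly many \emph{clusters}. Each is a union of components, and $w$ oscillates on it by at most $C_1\eta$, where we take $C_1\ge2$.

List the clusters of positive $\mu_y$-measure as $\Sigma_1,\Sigma_2,\dots$, from the highest down. Apply Lemma \ref{count} to each of them, with center $e^y$ and $\rho=3\sigma e^t$. It gives integers $m_k$ with
$$\mu_y(\Sigma_k)=m_k+O(\delta).$$
These sum to $n$, and $m_k\ge1$ by \eqref{mass}.

Put $n_k=m_1+\dots+m_k$, and let $n_{k-1}\le j\le n_k$. If $\Gamma_j$ is positive somewhere on a cluster below $\Sigma_k$, then it equals $1$ on $\Sigma_1,\dots,\Sigma_k$. Since $\av{\Gamma_j}=j+O(\delta)$, the $\mu_y$-integral of $\Gamma_j$ over the lower clusters is $O(\delta)$ in any case. Likewise the integral of $1-\Gamma_j$ over the higher clusters is $O(\delta)$. Therefore
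\begin{equation}\label{conc}
\int_{E\setminus\Sigma_k}\psi_j\,d\mu_y=O(\delta)\qquad\text{for }n_{k-1}<j\le n_k .
\end{equation}
With \eqref{sheets}, this gives $|u|^2=\av{w^2}+O(\eta)$ on $\Lc$. The omitted disks have total area $O(K\sigma^2)$, and $\int_Z\chi_s\av{w^2}=H(s)/h^2+O(\sigma)$. The last assertion of the lemma follows.

\smallskip
\emph{Step 4: slopes within a cluster.} We use a two-point interaction functional, an idea familiar from conservation laws \cite{gl}. Let $G_1(z)=\sqrt{z^2+\eta^2}$, and let primes denote values at a second point of $E$. Define
$$\mathcal B(y)=\iint G_1(w-w')\,d\mu_y\,d\mu_y,\qquad
\Vc(y)=\iint_{|w-w'|\le C_1\eta}(|\xi-\xi'|^2+\xi_3^2)\,d\mu_y\,d\mu_y .$$
To compute $\Delta\mathcal B$, use \eqref{second} when both derivatives fall on the same factor $\mu_y$, and use \eqref{first} once in each factor for the mixed terms. Differentiating the other factor in an error term costs at most $C\sigma^{-3}$. Thus
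$$\Delta\mathcal B=\iint G_1''(w-w')\bigl(|\xi-\xi'|^2+\xi_3^2+\xi_3'^{\,2}\bigr)d\mu_y\,d\mu_y+O(\sigma^{-3}\delta)\ \ge\ \frac c\eta\,\Vc-Ce^{-t/2}.$$
So $\mathcal B+4Ce^{-t/2}$ is bounded and subharmonic. Its Laplacian has bounded mass on $\{t>T+5\}$, whence
\begin{equation}\label{var}
\int_{\{t>T+5\}}\Vc\,dy\le C\eta .
\end{equation}

We draw two conclusions. First, if $p\in E'$ and $|y-\zeta(p)|<\sigma/4$, then the set in \eqref{mass} has $\mu_y$-measure at least $c$. By Fubini's theorem and \eqref{var}, $\int_{E'}\xi_3^2\,d\mu\le C\eta$. By \eqref{normal},
\begin{equation}\label{quartic}
\int_{E'}(r^2g^4+r^{-2})\,d\mu\le Ch^2\eta+Ce^{-2T}\le Ch^2\eta .
\end{equation}

Second, let $y\in\Lc$, and let $\bar\xi_k$ be the $\mu_y$-mean of $\xi$ on $\Sigma_k$. Then $\int_{\Sigma_k}|\xi-\bar\xi_k|^2d\mu_y\le\Vc(y)$. Put $d=\sqrt\Vc+\sigma^{-1}e^{-t/2}$. By \eqref{sheets}, \eqref{conc} and Cauchy--Schwarz, $Du_j=\bar\xi_k+O(d)$ for $n_{k-1}<j\le n_k$. Also $\av{\xi\otimes\xi}=\sum m_k\bar\xi_k\otimes\bar\xi_k+O(d^2)$. Using \eqref{energy} and \eqref{var}, we get
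\begin{equation}\label{quadr}
\int_\Lc\Bigl|\av{\xi\otimes\xi}-\sum_jDu_j\otimes Du_j\Bigr|\le C\int_\Lc\bigl(d^2+d\,\av{|\xi|^2}^{1/2}\bigr)\le C\eta^{1/2}.
\end{equation}

\smallskip
\emph{Step 5: the field $S$.} Let $P=I-N\otimes N$. For a compactly supported field $Y=(Y_1,Y_2)$ on $Z$, the horizontal field $r(Y_1e_r+Y_2e_\theta)$ has divergence $P:(DY+Y_1I)$ along $E$. Its integral over $E$ vanishes, and the same is true for a horizontal plane. Hence the matrix-valued measure $\zeta_\#(P\,dA)-ne^{2t}I\,dy$ satisfies \eqref{divS}. That equation has constant coefficients, so it is also satisfied by the mollification
$$S_0=\mathbf e\,I-\av{r^2N\otimes N}^\circ,\qquad\mathbf e=\av{r^2(1-\tfrac12g^2)}-n\,\omega*e^{2t}.$$
Because $U_n$ is harmonic, the field
$$S_1=(n\,\ba\otimes\ba+h\,\ba\otimes DU_n+h\,DU_n\otimes\ba)^\circ$$
has zero trace and zero divergence. Therefore $S=h^{-2}(S_0+S_1)$ satisfies \eqref{divS}.

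For $y\in\Lc$, apply Lemma \ref{count} to $E$ over the disk used in Step 3. The integer is $n$ by \eqref{tv}, so
$$|\mathbf e(y)|\le C\sigma^{-2}\int_{\zeta^{-1}\dd(y,10\sigma)}g^4\,dA .$$
By \eqref{quartic}, $\int_\Lc|\mathbf e|\le Ch^2\eta$. By \eqref{normal} and \eqref{sheets},
$$\av{r^2N\otimes N}^\circ=S_1+h^2\av{\xi\otimes\xi}^\circ+O\bigl(\av{r^2g^4+r^{-2}}+\sigma^{-2}t^2e^{-2t}+hte^{-t}\bigr).$$
The error has integral $O(h^2\eta)$ over $\Lc$, by \eqref{quartic} and $h\ge e^{-T/2}$. Now \eqref{quadr} completes the proof.
\end{proof}

We have no estimate for $S$ inside the omitted disks, where necks may carry most of the energy. We shall enclose these disks in larger ones on which the integral of $\tr S$ has a favorable sign. The selection resembles that in Cartan's covering lemma.

\medskip
\noindent{\bf Proof of Theorem \ref{model}:}
Take $u$, $S$ and $p_i$ from Lemma \ref{approx}. We use \eqref{riesz} after translating $t$ by $T+4$. In this proof $i$ and $l$ range only over those points with $t>T+7$.

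Let $\tilde\la$ be $\la$ plus an atom of mass $\eta^5$ at each $p_i$. The added mass is at most $\eta$. Choose $s_i$ to maximize $s^{-\vt}\tilde\la(\overline\dd(p_i,s))$ over $s\ge\sqrt\sigma$, and put $m_i=\tilde\la(\overline\dd(p_i,s_i))$. Then
\begin{equation}\label{growth}
\tilde\la(\overline\dd(p_i,s))\le m_i(s/s_i)^\vt\quad(s\ge s_i),\qquad
s_i\le\sqrt\sigma\,(C\eta^{-5})^{1/\vt}\le\sigma^{1/4}.
\end{equation}

Let $L\ge3$, and consider the circles $\partial\dd(p_i,R)$ with $Ls_i\le R\le2Ls_i$. Let $\nu=e^{i\tau}$ be the outward normal. On such a circle write
$$R\,Du_j=\alpha_j\nu+\Rc_j,\qquad\alpha_j=\frac1{2\pi}(\la_j-\la_{j-1})(\overline\dd(p_i,s_i)),$$
and let $\|\Rc\|$ be the $L^2(d\tau)$ norm of the remainder. Let $\kappa_i$ be the added mass in $\overline\dd(p_i,s_i)$. The partial sums of $2\pi\alpha$ are the masses of the $\la_j$ in this disk, so
\begin{equation}\label{alpha}
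m_i\le C(n)|\alpha|+\kappa_i .
\end{equation}

We estimate $\Rc$ from \eqref{riesz}. The kernel $\Kc(y)$ equals $y/(2\pi|y|^2)+O(1)$ near $0$ and is bounded elsewhere. The bounded terms contribute $O(R)$. The singular term contributes $O(m_i/L)$ from inside $\overline\dd(p_i,s_i)$. A unit mass at distance $\rho>s_i$ from $p_i$ contributes at most $CR\,|R^2-\rho^2|^{-1/2}$ to $\|\Rc\|$, and the mean of this over $R$ is at most $C\min\{1,Ls_i/\rho\}$. By \eqref{growth},
$$\int_{\{\rho>s_i\}}\min\{1,Ls_i/\rho\}\,d\la\le m_i\int_0^1\bigl((L/x)^\vt-1\bigr)dx=m_i\Bigl(\frac{L^\vt}{1-\vt}-1\Bigr).$$
So the mean of $\|\Rc\|$ over $R$ is at most
$$C(n)\Bigl(\frac1L+\frac{L^\vt}{1-\vt}-1\Bigr)m_i+C(n)Ls_i .$$

Choose $L$ large and then $\vt$ small, depending only on $n$. We claim that each of the following conditions then fails for at most a tenth of the radii $R\in[Ls_i,2Ls_i]$:
\begin{enumerate}
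\item[(a)] $2\|\Rc\|^2\le|\alpha|^2+\kappa_i^2+Cs_i^2$;
\item[(b)] $\partial\dd(p_i,R)\subset\Lc$;
\item[(c)] $R\int_{\Lc\cap\partial\dd(p_i,R)}|S+Q|\le20\int_{\Lc\cap\dd(p_i,2Ls_i)}|S+Q|$;
\item[(d)] $\partial\dd(p_i,R)$ misses every $\overline\dd(p_l,2Ls_l)$ with $s_l\le s_i$ and $|p_l-p_i|\ge Ls_i$.
\end{enumerate}
For (a) use \eqref{alpha} and Markov's inequality, which also gives (c). For (b) note that $80K\sigma=o(\sqrt\sigma)$.

In (d), only those $l$ with $|p_l-p_i|\le4Ls_i$ matter. For them $\overline\dd(p_i,s_i)\subset\overline\dd(p_l,5Ls_i)$, so \eqref{growth} at $p_l$ gives $m_l\ge m_is_l/(5Ls_i)$. Also $\overline\dd(p_l,s_l)$ lies in $\overline\dd(p_i,5Ls_i)\setminus\overline\dd(p_i,s_i)$, a set of $\tilde\la$-mass at most $m_i((5L)^\vt-1)$. Take a disjoint subfamily of the disks $\overline\dd(p_l,2Ls_l)$ whose triples cover all of them. Summing over this subfamily, the excluded radii have measure at most
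$$12L\sum s_l\le60L^2\bigl((5L)^\vt-1\bigr)s_i\le Ls_i/10$$
for small $\vt$. This proves the claim.

Choose $R_i$ satisfying (a)--(d), and put $\dd_i=\dd(p_i,R_i)$. Go through the indices in order of decreasing $s_i$, and retain $\dd_i$ if $p_i$ lies in no disk already retained. By (d), the retained disks are disjoint. By (b), they cover all the disks $\dd(p_i,40\sigma)$. There are $O(T)$ dyadic sizes among them, so the corresponding disks $\dd(p_i,2Ls_i)$ overlap at most $CT$ times.

The field $Y=1-e^{-(y-p_i)}$ is holomorphic, and the symmetric part of $DY$ is $(1-Y_1)I$. Hence \eqref{divS} gives $\dv(SY)=\tr S$. On $\partial\dd_i$ we have $Y=R_i\nu+O(R_i^2)$ and
$$R_i^2\,Q(\nu,\nu)=\tfrac12R_i^2\bigl(|\partial_\nu u|^2-|\partial_{i\nu}u|^2\bigr)\ge\tfrac14|\alpha|^2-|\Rc|^2 .$$
For large $T$ it follows that $-\int_{\partial\dd_i}Q(Y,\nu)\le-|\alpha|^2+2\|\Rc\|^2$. By (a), (b) and (c),
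$$\int_{\dd_i}\tr S=\int_{\partial\dd_i}S(Y,\nu)\le\kappa_i^2+Cs_i^2+C\int_{\Lc\cap\dd(p_i,2Ls_i)}|S+Q| .$$
The sum of the right-hand sides over the retained disks is at most $CT\eta^{1/2}$. Moreover $\int_\Lc|\tr S|\le C\eta^{1/2}$, because $\tr Q=0$.

By \eqref{usq}, $Q$ is integrable on $\{t>T+6\}$, and therefore so is $S$. Integrating \eqref{divS} in $\theta$ gives
$$\int_{\{t=s\}}S_{11}\,d\theta=-\int_{\{t>s\}}\tr S .$$
If $s>T+8$ and the circle $\{t=s\}$ misses the retained disks, then it lies in $\Lc$, and on it
$$\tfrac12\bigl(\|u_t\|^2-\|u_\theta\|^2\bigr)=\int Q_{11}\,d\theta\le\int|S+Q|\,d\theta+CT\eta^{1/2}.$$
The retained disks exclude a set of $s$ of measure at most $4LK\sigma^{1/4}\le\eta$. Among the other $s$, the last integral exceeds $\eta^{1/4}$ on a set of measure at most $C\eta^{1/4}$. Thus $u$ is $\eta^{1/5}$-balanced on $\{t>T+8\}$ when $T$ is large. Define $\gamma$ by $\eta^{1/5}=e^{-\gamma T}$, and translate by $T+8$.\qed

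\section{The rate of decay}

For an admissible map $u$ on $\{t>0\}$, put $X(t)=\|u\|^2$ and $\Hc(s)=\int\chi(t-s)X(t)\,dt$. If $u$ is smooth, \eqref{usq} gives
\begin{equation}\label{X}
X''\ge2\|u_t\|^2+2\|u_\theta\|^2,\qquad (X')^2\le4X\|u_t\|^2 .
\end{equation}

\begin{lem}\label{decay}
Let $u$ be smooth, admissible and $\ve$-balanced on $\{t>0\}$, with $0<\ve\le1/2$. There are $c,C>0$, depending only on $n$, such that for $s\ge4$
$$|\Hc'(s)|\le C(e^{-cs}+\sqrt\ve),\qquad\Hc(s)\le\sqrt{\Hc(s-1)\Hc(s+1)}+C\ve^{1/6}.$$
\end{lem}

\begin{proof}
For $s\ge1$ let $F(s)=\la(\{t>s\})$, and put $f_l=F(l)-F(l+1)$. The function $\int U_j\,d\theta$ is convex and bounded, so its derivative at $s$ is $-\la_j(\{t>s\})$. Hence $F(t)\le C\|u_t\|$.

The $\theta$-component of $\Kc$ has norm $C(e^{2|t|}-1)^{-1/2}$, as one sees from its Fourier series. We use this and \eqref{riesz} to bound $\|u_\theta\|$. Integrating $\|u_t\|\le\|u_\theta\|+\sqrt\ve$ over the nonexceptional $t\in[k,k+1]$, we obtain
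$$F(k+1)\le C\sum_{l\ge1}e^{-|k-l|}f_l+Ce^{-k}+C\sqrt\ve\qquad(k\ge2).$$
Multiply by $e^{ck}$, where $0<c\le1/2$, and sum over $2\le k\le m$. On the left, $f_l$ has coefficient at least $c^{-1}(e^{c\min\{m,l\}-c}-e^c)$. On the right, its coefficient is at most $Ce^{c\min\{m,l\}}$. So $A=\sum_lf_le^{c\min\{m,l\}}$ satisfies
$$c^{-1}e^{-c}A\le CA+Cc^{-1}(1+\sqrt\ve\,e^{cm}),$$
with $C$ independent of $c$. Fix $c$ small enough to absorb $CA$. Since $e^{cm}F(m)\le A$, we get $F(m)\le C(e^{-cm}+\sqrt\ve)$. By \eqref{riesz} again,
$$|\Hc'(s)|\le C\int_{\{|t-s|\le2\}}|Du|\le C\int\min\{1,e^{t-s}\}\,d\la+Ce^{-s}\le C(e^{-cs}+\sqrt\ve).$$

For the second inequality, note that $X$ is convex and bounded, so $|X'|\le C$ for $t\ge1$. At nonexceptional $t$, \eqref{X} gives $(X')^2\le XX''+2\ve X$. Put $\widetilde X=X+\ve^{1/3}$. For $t\ge1$ we then have $(\ln\widetilde X)''\ge-C\ve^{1/3}$ at nonexceptional $t$, and $(\ln\widetilde X)''\ge-C\ve^{-2/3}$ at all $t$. Thus
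$$\widetilde X(t)\le(1+C\ve^{1/3})\sqrt{\widetilde X(t-1)\widetilde X(t+1)}\qquad(t\ge2).$$
Integrate against $\chi_s$ and apply Cauchy--Schwarz.
\end{proof}

\noindent{\bf Proof of Theorem \ref{imm}(i):}
Suppose first that $n=1$. By Allard's regularity theorem, $E$ is, outside a compact set, a minimal graph over an exterior domain with gradient tending to zero. The expansion is then classical; see \cite{sc}. Assume from now on that $n\ge2$.

Apply Theorem \ref{model} with $T=s/2$, together with the first inequality of Lemma \ref{decay}. This gives $|H(s+1)-H(s)|\le Ce^{-cs}$. Since $H(s)\to0$, we conclude that $H(s)\le Ce^{-cs}$ for some $c>0$.

Next put $H_k=H(k)+e^{-k}$ and $\rho_k=H_{k+1}/H_k$ for large integers $k$. Apply Theorem \ref{model} with $T=k-12$, the second inequality of Lemma \ref{decay} with $s=4$, and \eqref{hH}. With Cauchy--Schwarz, they give
\begin{equation}\label{three}
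H_k\le\sqrt{H_{k-1}H_{k+1}}+Ce^{-\gamma k/6}H_{k-12}.
\end{equation}
Since $e^{2k}H_k\to\infty$, there are arbitrarily large $k_0$ at which $e^{2k}H_k$ exceeds all its earlier values. Then $\rho_{k_0-1}\ge e^{-2}$. Suppose that $k\ge k_0$ and that $\rho_l\ge e^{-3}$ for $k_0\le l<k$. Then $H_{k-12}\le e^{36}H_k$, and \eqref{three} yields
$$\rho_k\ge(1-Ce^{-\gamma k/6})\,\rho_{k-1}.$$
If $k_0$ is large, the product of all these factors exceeds $1/e$. By induction the inequality holds for every $k\ge k_0$.

Thus $\ln\rho_k$ is increasing up to exponentially small errors, and it has a limit $-2\beta$. We have $\beta>0$ because $H_k$ decays exponentially. Moreover $\ln\rho_k\le-2\beta+Ce^{-\gamma k/6}$, so $H_k\le Ce^{-2\beta k}$. By \eqref{hH}, $v=O(r^{-\beta})$. It remains to prove that $\beta\ge1/n$.

Suppose that $\beta<1/n$. Then $\beta<1/2$, so $e^{-k}=o(H_k)$ and $H(k+1)/H(k)\to e^{-2\beta}$. By \eqref{hH}, $h(k)^2$ is comparable to $H(k)$. Consider the maps of Theorem \ref{model} as $T\to\infty$ through the integers. By \eqref{usq}, a subsequence converges, weakly in $W^{1,2}_{\rm loc}$ and strongly in $L^2_{\rm loc}$, to an admissible map $u$. For this limit,
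\begin{equation}\label{geom}
\Hc(k)=c_1e^{-2\beta k}\qquad(k=2,3,\dots),\qquad c_1>0 .
\end{equation}
By lower semicontinuity, \eqref{X} holds for $u$ in the sense of distributions.

The gradients also converge in $L^1_{\rm loc}(dt;L^2(d\theta))$. Indeed, on a compact band each gradient is the convolution of $\Kc$ with a measure of bounded mass on a slightly larger band, plus the gradient of a locally bounded harmonic function. Since $\|\Kc\|\le C(1+|t|^{-1/2})$, the kernel can be approximated in this mixed norm by smooth kernels, and compactness follows. Passing to a further subsequence, we conclude that $\|u_t\|\le\|u_\theta\|$ for almost every $t$. Therefore, where $X>0$,
\begin{equation}\label{chain}
X''\ge2\|u_t\|^2+2\|u_\theta\|^2\ge4\|u_t\|^2\ge(X')^2/X .
\end{equation}
So $\ln X$ is convex there. A convex function cannot tend to $-\infty$ at a finite point, so $X>0$ everywhere.

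Now $X(t)\le\sqrt{X(t-1)X(t+1)}$. By \eqref{geom} and Cauchy--Schwarz, equality holds for $t\ge2$. Hence $X$ is a multiple of $e^{-2\beta t}$ for $t>1$, and \eqref{chain} consists of equalities there. It follows that $u_t=-\beta u$. That is, $u=e^{-\beta t}f(\theta)$, where $0\ne f\in W^{1,2}(S^1;\re^n)$ and
\begin{equation}\label{eig}
\int|f'|^2=\beta^2\int|f|^2 .
\end{equation}

Let $\Phi_j=f_1+\dots+f_j$. By admissibility, $\ell_j=\Phi_j''+\beta^2\Phi_j$ is a nonnegative measure and $\ell_n=0$. Since $0<\beta<1$, we have $\Phi_n=0$. For $j<n$ the ordering then gives $\Phi_j\ge0$, with strict inequality wherever $f\ne0$. So $\ell_j(S^1)=\beta^2\int\Phi_j>0$. On the other hand, by \eqref{eig},
$$\sum_{j<n}\int(f_j-f_{j+1})\,d\ell_j=\int\bigl(\beta^2|f|^2-|f'|^2\bigr)=0 .$$
Hence the graphs of $f_j$ and $f_{j+1}$ touch, for every $j<n$.

Start with the closed graph of $f_1$, and successively insert the graph of $f_{j+1}$ at a point where it touches that of $f_j$. The result is a single $W^{1,2}$ function of period $2\pi n$ that runs through each $f_j$ once. It has mean zero, so Wirtinger's inequality gives $\int|f'|^2\ge n^{-2}\int|f|^2$. This contradicts \eqref{eig}.\qed

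\medskip
\noindent{\bf Proof of Theorem \ref{imm}(ii)--(iv):}
Integrating \eqref{sub} against a cutoff function of $t$ and using (i), we get
\begin{equation}\label{grad}
\int_{E_s}|\nabla v|^2\,dA\le Ce^{-2s/n}.
\end{equation}
Since $g^4\le C(|\nabla v|^2+r^{-4})$, part (ii) follows from Lemma \ref{count} on the disks $\dd(x,|x|/2)$.

By the coarea formula, $\int_E\chi_s\nabla x_i\cdot\nabla t\,dA$ is $\int\chi$ times the $i$th component of the flux. For $i=3$ this integral tends to $2\pi na\int\chi$, by \eqref{tv} and \eqref{grad}. For $i=1$ we have $\nabla x_1\cdot\nabla t=r^{-1}(\cos\theta+O(g^2))$, so the integral tends to zero by \eqref{area} and \eqref{tv}. The case $i=2$ is the same, and (iii) follows.

For regular values $R$, let $m(R)=\int_{E\cap\{r=R\}}|\nabla t|$. By \eqref{basic}, \eqref{tv} and the identity $\Delta_Er^2=4-2g^2$,
\begin{gather*}
m(R)=2\pi n-\int_{\{r>R\}}(N_1^2-N_2^2)\,d\mu,\\
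2\Area(E\cap\{r\le R\})=R^2m(R)+\int_{\{r\le R\}}g^2\,dA+\text{const}.
\end{gather*}
By \eqref{normal}, $N\otimes N=r^{-2}\ba\otimes\ba+O(r^{-1}|\nabla v|+|\nabla v|^2+r^{-4})$. By \eqref{grad}, the integral of the error over $E_s$ with respect to $dA$ is $O(e^{-s/n})$. With \eqref{tv}, this gives
\begin{gather*}
R^2m(R)=2\pi nR^2-\pi na^2+O(R^{-1/n}),\\
\int_{\{r\le R\}}g^2\,dA=2\pi na^2\ln R+\text{const}+O(R^{-1/n}).
\end{gather*}
Part (iv) follows.\qed

\medskip
\noindent{\bf Proof of Corollary \ref{top}:}
By monotonicity the given representative has finitely many ends, so we may pass to a one-ended representative $E$. By the construction of the limit tangent plane \cite{chm}, some horizontal planar or catenoidal end lies in the closure of a component of $\re^3\setminus M$. By the maximum principle, its interior is either disjoint from $M$ or contained in $M$. After shrinking $E$, either $E$ is part of that end or it lies on one side of it. Reflecting if necessary, we may assume that
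$$\phi=x_3+c\,\ell\ge0\ \text{ on }E,\qquad\text{where }\ell=\ln|x|.$$

We have $\Delta_E\ell=2|x^\perp|^2/|x|^4\ge0$, which is integrable by the monotonicity formula. Thus $\phi$ is subharmonic, and its flux through spheres is bounded. For $I(s)=\int_E\chi(\ell-s)\phi|\nabla\ell|^2$ it follows that
$$I'(s)=\int_E\chi(\ell-s)\bigl(\nabla\phi\cdot\nabla\ell+\phi\,\Delta_E\ell\bigr)\le C+\int_E\chi(\ell-s)\,\phi\,\Delta_E\ell .$$
Let $\Phi(s)=\sup_{\ell\le s}\phi$. Since $|x|^{-2}=|\nabla\ell|^2+\frac12\Delta_E\ell$, the mean value inequality gives
$$\Phi(s)\le Cs+C\int_{\{\ell\le s+2\}}\phi\,\Delta_E\ell\le C's+e^{-3}\Phi(s+2).$$
In the last step we discarded a compact set outside which $\int\Delta_E\ell$ is small. As $\Phi(s)\le Ce^s$, iteration yields $\Phi(s)\le Cs$. Hence $|x_3|\le C\ln r$ far out, and Theorem \ref{imm} applies.\qed

\medskip
\noindent{\bf Examples with the slowest possible decay:}

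For $n\ge1$ and small complex $z\ne0$, set
$$x_1+ix_2=-\frac{\bar z^{\,-n}}{2n}-\frac{z^{n+2}}{2(n+2)},\qquad x_3=\operatorname{Re}z .$$
This is the conformal minimal immersion with Gauss map $z^{n+1}$ and height differential $dz$. On a small closed punctured disk it is proper, has one end, and lies in a slab. The end has multiplicity $n$, and $r\sim|z|^{-n}/2n$. Hence $a=b=0$ and
$$\limsup_{r\to\infty}\ r^{1/n}|x_3|=(2n)^{-1/n}>0 .$$
This proves the last assertion of Theorem \ref{imm}.

\begin{thebibliography}{99}

\bibitem{alm} F.~J. Almgren, Jr., \emph{Almgren's Big Regularity Paper}, World Scientific, 2000.

\bibitem{bi} Y.~Bi, Minimal surfaces with density two at infinity, arXiv:2611.08212.

\bibitem{bg} H.~Brezis and T.~Gallou\"et, Nonlinear Schr\"odinger evolution equations, \emph{Nonlinear Anal.} 4 (1980).

\bibitem{chm} M.~Callahan, D.~Hoffman and W.~H. Meeks III, The structure of singly-periodic minimal surfaces, \emph{Invent. Math.} 99 (1990).

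\bibitem{cm} T.~H. Colding and W.~P. Minicozzi II, Minimal submanifolds confined in space, arXiv:2605.15031.

\bibitem{col} P.~Collin, Topologie et courbure des surfaces minimales proprement plong\'ees de $\re^3$, \emph{Ann. of Math.} 145 (1997).

\bibitem{ckmr} P.~Collin, R.~Kusner, W.~H. Meeks III and H.~Rosenberg, The topology, geometry and conformal structure of properly embedded minimal surfaces, \emph{J. Differential Geom.} 67 (2004); arXiv:math/0401267.

\bibitem{fm} C.~Frohman and W.~H. Meeks III, The ordering theorem for the ends of properly embedded minimal surfaces, \emph{Topology} 36 (1997).

\bibitem{gl} J.~Glimm, Solutions in the large for nonlinear hyperbolic systems of equations, \emph{Comm. Pure Appl. Math.} 18 (1965).

\bibitem{hm} D.~Hoffman and W.~H. Meeks III, The asymptotic behavior of properly embedded minimal surfaces of finite topology, \emph{J. Amer. Math. Soc.} 2 (1989).

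\bibitem{ki} C.~O. Kiselman, The partial Legendre transformation for plurisubharmonic functions, \emph{Invent. Math.} 49 (1978).

\bibitem{kmw} B.~Krummel, P.~Minter and N.~Wickramasekera, A branch set stratification for stationary varifolds with epsilon-regularity, arXiv:2606.01511.

\bibitem{oai} OpenAI, Almost-everywhere regularity of stationary integral varifolds, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{sc} R.~Schoen, Uniqueness, symmetry, and embeddedness of minimal surfaces, \emph{J. Differential Geom.} 18 (1983).

\bibitem{si} L.~Simon, \emph{Lectures on Geometric Measure Theory}, Australian National University, 1983.

\bibitem{tr} M.~Traizet, A balancing condition for weak limits of families of minimal surfaces, \emph{Comment. Math. Helv.} 79 (2004).

\end{thebibliography}

\end{document}
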